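\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\nrm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\dv}{div}

\title{Stable shock formation and viscous fingering\\ for two-phase flow in porous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the first singularity of the Buckley--Leverett equation coupled with Darcy's law, in any dimension $d\geq2$. The shock that forms in this system may be Saffman--Taylor unstable. The pressure then amplifies perturbations at a rate comparable to the blow-up rate, with a constant $\gamma$ that can be arbitrarily large. We prove that shock formation is nevertheless stable. Every planar shock formation, of any amplitude and for any mobility function, persists under perturbations without symmetry that are small in $C^m$ for some $m$. Fingering shows up in the value of $m$: for waves of small amplitude, $C_d(1+\gamma)$ derivatives suffice and $\gamma/(2d+12)$ derivatives do not.

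The stability theorem holds for non-planar shocks and for a class of hyperbolic--elliptic systems that includes heterogeneous media, gravity and the macroscopic porous media equation. To our knowledge, it is the first description of shock formation without symmetry for these systems. The proof rests on estimates for the pressure that remain valid when characteristic surfaces collide.
\end{abstract}

\section{Introduction}

This article concerns shock formation in the basic model of immiscible two-phase flow in a porous medium without capillarity, the \emph{Buckley--Leverett--Darcy system}
\begin{equation}\label{BL}\tag{BL}
\p_t s+\dv\big(f(s)u\big)=0,\qquad u=\lambda(s)(e_1-\nabla p),\qquad \dv u=0 .
\end{equation}
We work on $\T^d=(\R/\mathbb Z)^d$ with $d\geq2$. Here $s$ is the saturation of one phase, $u$ is the total velocity, $p$ is periodic, and $e_1$ is an imposed mean pressure drop. The fractional flow $f$ and the total mobility $\lambda>0$ are arbitrary smooth functions. Our stability results apply more generally to
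\begin{equation}\label{G}\tag{G}
\p_t s+V(x,s,\nabla p)\cdot\nabla s=R(x,s,\nabla p),\qquad \dv\big(A(x,s)\nabla p+G(x,s)\big)=0,
\end{equation}
where all coefficients are smooth and $A$ is symmetric and positive definite. This class contains \eqref{BL}, its versions with gravity and with variable porosity and permeability, and the \emph{macroscopic porous media equation} \cite{Otto,CFG}
\begin{equation}\label{mIPM}\tag{mIPM}
\p_t s+\dv(sv)+\p_{2}(s^2)=0,\qquad v=-\nabla p-se_2,\qquad \dv v=0 .
\end{equation}

For data depending only on $x_1$, the velocity in \eqref{BL} is a constant $Qe_1$. The system is then a scalar conservation law, and the formation of shocks is classical \cite{BL}. In several dimensions a second effect appears. A front is subject to the Saffman--Taylor instability \cite{ST} when the fluid behind it is more mobile than the fluid ahead. Without capillarity, the growth rate is proportional to the wave number. It is therefore not clear that a steepening wave ever reaches the shock, since it might break up into fingers first.

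A formal computation shows that the two effects have the same strength. Let a planar wave blow up at time $\bar T$. At its steepest point, a perturbation $r$ of very short transverse wavelength obeys
\begin{equation}\label{gamma}
\frac{dr}{dt}=\frac{1+\gamma(s)}{\bar T-t}\,r,\qquad \gamma(s):=\frac{f'(s)\lambda'(s)}{f''(s)\lambda(s)} .
\end{equation}
The term $1$ comes from compression and the term $\gamma$ comes from the pressure. When $f'>0$, the weak shocks near $s$ have an unfavorable mobility ratio if $\gamma(s)>0$. Thus the nonlocal term is not of lower order at the singularity, and its coefficient need not be small.

We show that fingering does not prevent smooth solutions from forming a shock. Its effect is a finite loss of derivatives, of size comparable to $\gamma$.

\subsection{First statement of the main results and discussion}

\begin{theorem}[Stability of planar shock formation]\label{thm:planar}
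Let $\bar s_0=\bar s_0(x_1)$ be smooth, with $f'(\bar s_0)$ not constant, and let $\bar T$ be the blow-up time of the corresponding solution of \eqref{BL}. There are an integer $m$ and constants $\delta,C>0$ such that the following holds for all $s_0\in C^\infty(\T^d)$ with $\nrm{s_0-\bar s_0}_{C^m}<\delta$.

The solution with data $s_0$ blows up at a finite time $T$, and $T\to\bar T$ as $s_0\to\bar s_0$ in $C^m$. The functions $s$ and $u$ stay bounded, and they are smooth up to time $T$ in coordinates adapted to the characteristics. Moreover $\nrm{\nabla s(t)}_{L^\infty}\simeq(T-t)^{-1}$ as $t\to T$, and
\begin{equation}\label{cube}
\nrm{\nabla^2s(t)}_{L^\infty}\leq C\big(1+\nrm{\nabla s(t)}_{L^\infty}\big)^3\qquad\text{for }0\leq t<T .
\end{equation}
If the global minima of $\p_1\big(f'(\bar s_0)\big)$, as a function of $x_1$, are nondegenerate, then $s$ and $u$ stay bounded in $C^{1/3}$, and $s(T)\notin C^\theta$ for every $\theta>1/3$.
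\end{theorem}

There is no assumption on the amplitude of $\bar s_0$ or on the size and sign of $\gamma$. The profile may also be degenerate. For instance, a whole slab may collapse to a discontinuity at time $\bar T$. The second theorem determines the order of magnitude of $m$ for small waves.

\begin{theorem}[The cost of fingering]\label{thm:finger}
Let $s^\circ\in\R$ satisfy $f''(s^\circ)\neq0$ and $\gamma:=\gamma(s^\circ)>0$. Let $\bar s_0=s^\circ+\varepsilon\sin2\pi x_1$, with $\varepsilon>0$ small enough.
\begin{enumerate}
\item Theorem~\ref{thm:planar} holds with some $m\leq C_d(1+\gamma)$, where $C_d$ depends only on $d$.
\item If $2\leq m\leq\gamma/(2d+12)$, then Theorem~\ref{thm:planar} fails with this $m$. More precisely, for every $C$ there are smooth data, arbitrarily close to $\bar s_0$ in $C^m$, whose solution violates \eqref{cube} at some time before $\bar T$.
\end{enumerate}
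\end{theorem}

\begin{remark}[No finite regularity suffices for the standard model]
Take quadratic relative permeabilities, that is, $\lambda=s^2+M(1-s)^2$ and $f=s^2/\lambda$, with viscosity ratio $M\neq1$. Then $f''$ changes sign at a point of $(0,1)$ where $f'\lambda'\neq0$. On one side of this point $\gamma(s)\to+\infty$. Hence every planar shock formation in this model is stable in $C^\infty$, but no single $m$ works for all of them.
\end{remark}

\begin{remark}[Non-planar shocks]
Theorem~\ref{thm:planar} is a special case of Theorem~\ref{thm:main}, which states that forming a \emph{regular shock} is an open condition for \eqref{G}. Theorem~\ref{thm:dense} shows that such shocks can be created near any point at which the system is genuinely nonlinear, by a localized perturbation that is small in $L^\infty$.
\end{remark}

\begin{remark}[Scope]
We do not continue the solution past the time $T$, and we do not claim that every singularity of \eqref{G} is a shock. Our definition of a regular shock requires the characteristic surfaces to be graphs over a fixed coordinate hyperplane.
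\end{remark}

\subsection{Prior works}

\begin{itemize}
\item \textbf{Two-phase flow.} Local existence of smooth solutions was proved by Schroll--Tveito \cite{SchT}. Weak solutions have been constructed when Darcy's law is regularized, for instance by Chemetov--Neves \cite{CN}. There is a large literature on the linear stability of displacements; see \cite{ST,Homsy,RT}. Hickernell--Yortsos \cite{HY} found that short waves on a graded miscible profile grow at a rate set by the logarithmic derivative of the mobility. This is the mechanism behind \eqref{gamma}.

The closest nonlinear result that we know is due to Castro--Faraco--Gebhard \cite{CFG}. They treat the reverse process for \eqref{mIPM}, in which an interface opens into a mixing zone. They follow the level sets of $s$, find that the resulting equation loses a derivative as the level sets merge, and solve it for analytic interfaces.

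\item \textbf{Shock formation in several dimensions.} For quasilinear wave equations and compressible fluids, the geometric theory goes back to Alinhac \cite{Al99} and Christodoulou \cite{Chr}. Stability of plane-symmetric shock formation was proved by Speck--Holzegel--Luk--Wong \cite{SHLW} and Luk--Speck \cite{LS}. Speck \cite{Sp} treated transport equations coupled to symmetric hyperbolic systems. See also \cite{BSV,SV,KWYY} for the Euler equations. All of these systems have finite speed of propagation.

\item \textbf{Nonlocal equations.} Shock formation is known for the Burgers--Hilbert equation, by Yang \cite{Yang}, and for the three-dimensional electron Euler--Poisson system, by Qiu--Zhao \cite{QZ}. There the nonlocal term is a source that becomes negligible at the scale of the singularity. In \eqref{BL} it is part of the characteristic velocity. Recently Zheng \cite{Zh} and Dai \cite{Dai} obtained blow-up for the incompressible porous media equation. That equation also has the form \eqref{G}, but its characteristic flow preserves volume, so the mechanism is different.
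\end{itemize}

\subsection{Strategy of the proof}

We foliate the torus by graphs $x_1=h(t,\xi,y)$ that move with the velocity $V$. A shock forms when $\mu=\p_\xi h$ vanishes. Write $\mu_*=\min\mu$.

\begin{enumerate}
\item \emph{The pressure when $\mu=0$.} In the variables $(\xi,y)$, the pressure equation can be written as a first-order system that never divides by $\mu$. It resembles the first-order formulation of elliptic equations in \cite{AAM}. We estimate its solution uniformly in $\mu\geq0$, with a fixed loss of derivatives. The main tools are div-curl orthogonality, a trace inequality along vertical circles, and Glaeser's inequality $|\nabla_y\mu|\lesssim\sqrt\mu$ \cite{Gl}.

\item \emph{Top order.} We differentiate $m$ times in $y$ only, and remove the loss of derivatives with Alinhac's good unknown \cite{Al89}. The price is a factor $\mu_*^{-1}$ in the energy inequality. Its coefficient is independent of $m$, and it is comparable to $|\gamma|$ for small planar waves. So the top-order norm grows at most like $\mu_*^{-\Lambda}$, with $\Lambda$ independent of $m$.

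\item \emph{Lower order.} If $m\gg\Lambda$, interpolation shows that the low derivatives have integrable singularities in time. They are therefore bounded after one integration. Allowing the top-order energy to blow up in this way is an idea of Christodoulou \cite{Chr}.

\item \emph{Instability.} We follow a short transverse wave that grows according to \eqref{gamma}. The $L^2$ estimate for the remainder has almost the same growth rate, so a bootstrap argument in the style of Guo--Strauss \cite{GS} applies.
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{sec:prel} derives the equations in characteristic variables. Section~\ref{sec:main} states the general theorems and reduces them to a lemma on the pressure (Lemma~\ref{lem:pressure}) and a bootstrap lemma (Lemma~\ref{lem:boot}). These are proved in Sections~\ref{sec:pressure} and~\ref{sec:est}. Section~\ref{sec:finger} proves the second part of Theorem~\ref{thm:finger}.

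\section{Preliminaries}\label{sec:prel}

\subsection{Notation and conventions}

Vectors are split as $W=(W_1,W_\perp)\in\R\times\R^{d-1}$. We write $q=(\xi,y)\in\T\times\T^{d-1}$ and $Z^\alpha=\p_y^\alpha$. The array of all $Z^\alpha w$ with $|\alpha|=n$ is denoted by $Z^nw$ and carries the Euclidean norm. The symbol $\nrm{\cdot}$ is the norm of $L^2(\T^d)$, and
\[
\nrm{w}_n^2=\sum_{|\alpha|\leq n}\nrm{Z^\alpha w}^2
\]
is the \emph{tangential} Sobolev norm. The spaces $C^k$ and $H^k$ involve derivatives in all directions. We set $[Z^\alpha,v,w]=Z^\alpha(vw)-vZ^\alpha w-wZ^\alpha v$.

We use the Gagliardo--Nirenberg--Moser inequalities \cite[Ch.~13]{Tay}, applied in $y$ for each $\xi$. If $|\alpha|+|\beta|\leq n$, then
\begin{equation}\label{moser}
\nrm{Z^\alpha v\,Z^\beta w}\leq C_n\big(\nrm{v}_{L^\infty}\nrm{w}_n+\nrm{w}_{L^\infty}\nrm{v}_n\big).
\end{equation}
For smooth $F$ we have $\nrm{F(q,w)}_n\leq C(1+\nrm w_n)$, with $C$ depending on $\nrm{w}_{L^\infty}$. For $|\alpha|=n\geq2$,
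\begin{equation}\label{moser2}
\begin{aligned}
\nrm{[Z^\alpha,v,w]}&\leq C(\nrm v_{n-1}+\nrm w_{n-1}),\\
\nrm{Z^\alpha F(q,w)-\p_wF\,Z^\alpha w}&\leq C(1+\nrm w_{n-1}),
\end{aligned}
\end{equation}
with $C$ depending on the $C^1$ norms of $v$ and $w$. Finally, Taylor's formula gives Glaeser's inequality: if $\mu\geq0$, then
\begin{equation}\label{glaeser}
|\nabla_y\mu|^2\leq2\nrm{\nabla_y^2\mu}_{L^\infty}\,\mu .
\end{equation}

\subsection{Local theory}

\begin{lemma}\label{lem:lwp}
For $s_0\in C^\infty(\T^d)$, system \eqref{G} has a unique maximal smooth solution. It continues as long as $\nrm{s}_{C^2}$ stays bounded. Suppose that $\bar s$ is a smooth solution on $[0,t_1]$, that $n>d/2+2$, and that smooth data converge to $\bar s(0)$ in $H^n$. Then their solutions eventually exist on $[0,t_1]$, and $(s,\nabla p)\to(\bar s,\nabla\bar p)$ in $C([0,t_1];H^n)$.
\end{lemma}

\begin{proof}
This is standard. Schauder theory and differentiation of the pressure equation give $\nrm{\nabla p}_{C^1}\leq C$ and $\nrm{\nabla p}_{H^n}\leq C(1+\nrm s_{H^n})$, with $C$ depending on $\nrm s_{C^2}$. On bounded subsets of $H^n$, the map $s\mapsto\nabla p$ is Lipschitz for the $L^2$ norm and for the $H^n$ norm. The energy method for transport equations \cite[Ch.~16--17]{Tay} then applies. For the last assertion, estimate $s-\bar s$ in $H^n$, using that $\bar s\in H^{n+1}$.
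\end{proof}

\subsection{Derivation of the equations in characteristic variables}

Let $s$ be a smooth solution of \eqref{G}. A \emph{characteristic foliation} is a smooth function $h(t,\xi,y)$ such that $h-\xi$ is periodic, $\p_\xi h>0$, and
\[
\p_th+V_\perp\cdot\nabla_yh=V_1\qquad\text{at }x=\Phi(t,q):=(h(t,q),y).
\]
This says that the flow of $V$ carries the graphs $\{x_1=h(t,\xi,\cdot)\}$. The foliation is determined by its value at one time. It persists as long as $s$ is smooth and the transported surfaces remain graphs. Set
\begin{gather*}
\sigma=s\circ\Phi,\qquad \Pi=(\nabla p)\circ\Phi,\qquad \mu=\p_\xi h,\qquad N=(1,-\nabla_yh),\\
\Theta=(h-\xi,\sigma),\qquad \Xi=(\mu,\p_\xi\sigma),\qquad \mu_*=\min_q\mu .
\end{gather*}
Since $\int_0^1\mu\,d\xi=1$ for every $y$, we have $\mu_*\leq1$. From now on $A,G,V,R$ are evaluated at $(\Phi,\sigma,\Pi)$. We put $U=A\Pi+G$ and $D=\p_t+V_\perp\cdot\nabla_y$. The chain rule gives
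\begin{equation}\label{evol}
D\Theta=\mathcal F(q,\Theta,\Pi),\qquad \mathcal F:=(V_1,R).
\end{equation}

For a vector field $W$ define
\[
\omega(W)=(\mu W_1,\ W_\perp+W_1\nabla_yh),\qquad \varphi(W)=(N\cdot W,\ \mu W_\perp).
\]
A direct computation shows that
\begin{equation}\label{pair}
\omega(W)\cdot\varphi(\tilde W)=\mu\,W\cdot\tilde W .
\end{equation}
For a function $g$ and a vector field $w$, we also have $\nabla_q(g\circ\Phi)=\omega((\nabla g)\circ\Phi)$ and $\dv_q\varphi(w\circ\Phi)=\mu\,(\dv w)\circ\Phi$. These identities do not need $\mu>0$. The pressure equation becomes
\begin{equation}\label{E}\tag{E}
\omega(\Pi)\text{ is the gradient of a periodic function},\qquad \dv_q\varphi(U)=0 .
\end{equation}

Equation \eqref{E} determines $\p_\xi\Pi$ without division by $\mu$. Indeed, the relation $\p_\xi\omega(\Pi)_\perp=\nabla_y\omega(\Pi)_1$ and the divergence equation read
\[
\p_\xi\Pi=N\,\p_\xi\Pi_1+\mu\,(0,\nabla_y\Pi_1),\qquad N\cdot\p_\xi U=-\mu\dv_yU_\perp .
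\]
We insert the first identity into the second and use $N\cdot AN>0$. The result has the form
\begin{equation}\label{normal}
\p_\xi\Pi=\mu\,\mathcal C(q,\Theta,\nabla_y\Theta)\nabla_y\Pi+\mathcal E(q,\Theta,\nabla_y\Theta,\Pi)\,\Xi ,
\end{equation}
with smooth coefficients $\mathcal C$ and $\mathcal E$. Differentiating \eqref{evol} in $\xi$ and using \eqref{normal}, we get
\begin{equation}\label{evolXi}
D\Xi=\mu\,\mathcal C_1(q,\Theta,\nabla_y\Theta,\Pi)\nabla_y\Pi+\mathcal E_1(q,\Theta,\nabla_y\Theta,\Pi)\,\Xi .
\end{equation}
The first component of \eqref{evolXi} is $D\mu=N\cdot\p_\xi V$. At a point where $\mu=0$, the two identities above give
\begin{equation}\label{Gamma}
N\cdot\p_\xi V=\Gamma\,\p_\xi\sigma,\qquad
\Gamma:=N\cdot\p_sV-\frac{N\cdot(\p_sA\,\Pi+\p_sG)}{N\cdot AN}\;N\cdot(\p_\Pi V)N .
\end{equation}
The function $\Gamma=\Gamma(x,s,\Pi,N)$ measures genuine nonlinearity in the direction $N$. It equals $f''(s)\,u\cdot N$ for \eqref{BL} and $2N_2$ for \eqref{mIPM}.

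\subsection{Planar solutions}\label{sub:planar}

Let $\bar s$ solve \eqref{BL} with data $\bar s_0(x_1)$. Then $u=Qe_1$ with $Q=(\int\lambda(\bar s)^{-1}dx_1)^{-1}$. This number is constant in time, because a smooth solution of $\p_t\bar s+Q(t)\p_1f(\bar s)=0$ conserves the integral of every function of $\bar s$. In characteristic variables,
\begin{equation}\label{planar}
\bar h=\xi+tQf'(\bar s_0(\xi)),\qquad \bar\sigma=\bar s_0(\xi),\qquad \bar\Pi=\Big(1-\frac{Q}{\lambda(\bar\sigma)}\Big)e_1 .
\end{equation}
Thus $\bar\mu=1+t\,v(\xi)$, where $v=Q\,\p_\xi\big(f'(\bar s_0)\big)$. If $f'(\bar s_0)$ is not constant, then $\bar\mu$ first vanishes at $\bar T=-1/\min v$, and $\p_t\bar\mu=-1/\bar T$ at its zeros.

\section{Precise formulation of the main theorems and reduction to the main bootstrap lemma}\label{sec:main}

\subsection{Compressive states}

A \emph{state} is a pair $\Theta=(h-\xi,\sigma)\in C^\infty(\T^d;\R^2)$ with $\mu=\p_\xi h\geq0$. We allow $\mu$ to vanish.

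\begin{lemma}[Pressure lemma]\label{lem:pressure}
For every state, \eqref{E} has a unique smooth solution $\Pi=\Pi[\Theta]$. There is $r=r(d)$ such that, for every $k$,
\[
\nrm{\Pi[\Theta]}_{C^k}\leq C,\qquad \nrm{\Pi[\Theta]-\Pi[\tilde\Theta]}_{C^k}\leq C\nrm{\Theta-\tilde\Theta}_{C^{k+r}} .
\]
The constant depends only on $k$, on the system, and on a bound for $\Theta$ and $\tilde\Theta$ in $C^{k+r}$.
\end{lemma}

A state is \emph{compressive} if $\{\mu=0\}$ is nonempty and $N\cdot\p_\xi V<0$ on this set. To define its loss exponent, let
\begin{equation}\label{LPsi}
\mathcal LW=(N\cdot AW,\ W_\perp+W_1\nabla_yh),\qquad \Psi=(\Pi_1,U_\perp),
\end{equation}
and let $a_0$ be the minimum over $q$ of the smallest eigenvalue of $A$. Set
\begin{equation}\label{c12}
c_1=\frac{2}{a_0}\sup_q|\mathcal L^T\p_\xi\Psi|,\qquad
c_2=\sup_{q,\ |W|=1}\big|(\p_\Pi\mathcal F)W-\big((\p_\Pi V_\perp)W\big)\cdot\nabla_y\Theta\big| ,
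\end{equation}
and, for a compressive state,
\begin{equation}\label{Lambda}
\kappa=\frac12\min_{\{\mu=0\}}|N\cdot\p_\xi V|,\qquad \Lambda=2+\frac{c_1c_2}{\kappa}.
\end{equation}

\subsection{Regular shocks and the main theorems}

\begin{definition}\label{def:shock}
A smooth solution of \eqref{G} on $[0,T)$ \emph{forms a regular shock} at time $T$ if it has a characteristic foliation on some interval $[t_0,T)$ with the following properties.
\begin{enumerate}
\item $\Theta$ and $\Pi$ extend smoothly to $[t_0,T]\times\T^d$.
\item The set $\mathcal Z=\{q:\mu(T,q)=0\}$ is nonempty, and $\p_t\mu(T,\cdot)<0$ on $\mathcal Z$.
\end{enumerate}
The shock is \emph{cubic} if $\p_\xi^2\mu(T,\cdot)>0$ on $\mathcal Z$. It is a \emph{point shock} if $\mathcal Z$ is a single point and the Hessian of $\mu(T,\cdot)$ is positive definite there.
\end{definition}

On $\mathcal Z$ we have $\nabla_y\mu=0$, and hence $\p_t\mu=D\mu$. So the second condition says that the state $\Theta(T)$ is compressive.

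\begin{lemma}\label{lem:descr}
At a regular shock, $s$ and $\nabla p$ stay bounded and $\nrm{\nabla s(t)}_{L^\infty}\simeq(T-t)^{-1}$ as $t\to T$. The limit $s(T)$ is smooth outside $\Phi(T,\mathcal Z)$. If the shock is cubic, then $s$ and $\nabla p$ stay bounded in $C^{1/3}$, and $s(T)\notin C^\theta$ for $\theta>1/3$.
\end{lemma}

\begin{proof}
By compactness $\mu\geq c(T-t)$, so $|\nabla s|\leq C/(T-t)$. At $q_*\in\mathcal Z$ we have $\mu\leq C(T-t)$, and $\p_\xi\sigma(T,q_*)\neq0$ by \eqref{Gamma}. Since $(\p_1s)\circ\Phi=\p_\xi\sigma/\mu$, the lower bound follows. Smoothness outside $\Phi(T,\mathcal Z)$ follows from the inverse function theorem.

If the shock is cubic, there is $c>0$ such that $\p_\xi^2\mu\geq c$ wherever $\mu\leq c$. On a short $\xi$-interval of length $l$, either $\mu\geq c/2$ throughout or $\mu\leq c$ throughout. In both cases $\int\mu\,d\xi\gtrsim l^3$, because $\mu\geq0$. Hence $|\Phi(t,q)-\Phi(t,\tilde q)|\gtrsim|q-\tilde q|^3$, which gives the $C^{1/3}$ bound. Moving from $q_*$ by $l$ in the $\xi$ direction changes $h(T)$ by $O(l^3)$ and changes $\sigma(T)$ by an amount comparable to $l$. This excludes larger exponents.
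\end{proof}

\begin{theorem}[Stability of regular shocks]\label{thm:main}
Let a solution $\bar s$ of \eqref{G} form a regular shock at time $\bar T$, with foliation $\bar h$ on $[t_0,\bar T]$. Let $\Lambda$ be the exponent \eqref{Lambda} of $\bar\Theta(\bar T)$. For each $k\geq3$ there is $m\leq C_{d,k}\Lambda$ with the following property. For every $\epsilon>0$ there is $\delta>0$ such that all smooth data with $\nrm{s_0-\bar s(0)}_{C^m}<\delta$ form a regular shock at a time $T$, and
\[
|T-\bar T|<\epsilon,\qquad \sup_{t_0\leq t\leq T}\nrm{\Theta(t)-\bar\Theta(\min\{t,\bar T\})}_{C^k}<\epsilon .
\]
For small $\delta$, estimate \eqref{cube} holds with a uniform constant. If the shock of $\bar s$ is cubic, or is a point shock, then so is that of $s$.
\end{theorem}

\begin{theorem}[Creation of point shocks]\label{thm:dense}
Let $s_0\in C^\infty(\T^d)$ have pressure $p_0$, and suppose that $\Gamma(x_0,s_0(x_0),\nabla p_0(x_0),e_1)\neq0$ at some point $x_0$. For every $\epsilon>0$ there is a smooth $\tilde s_0$ such that $\tilde s_0=s_0$ outside $B_\epsilon(x_0)$ and $\nrm{\tilde s_0-s_0}_{L^\infty}<\epsilon$, and whose solution forms a point shock in $B_\epsilon(x_0)$ before time $\epsilon$.
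\end{theorem}

The class \eqref{G} is invariant under permutations of the coordinates. So Theorem~\ref{thm:dense} applies to \eqref{BL} wherever $f''(s_0)u_0\neq0$, and to \eqref{mIPM} everywhere. The resulting shocks are stable by Theorem~\ref{thm:main}.

\subsection{Main bootstrap lemma}

\begin{lemma}[Main bootstrap lemma]\label{lem:boot}
Let $\Theta^0$ be a compressive state with constants $\kappa,\Lambda$, and let $k_0=r+3$. There is $\delta_0>0$ such that the following holds. Let $\Theta(t)$, $0\leq t<t_1$, come from a smooth solution with a characteristic foliation, and assume
\begin{equation}\label{B}\tag{B}
\nrm{\Theta(t)-\Theta^0}_{C^{k_0}}\leq\delta_0 .
\end{equation}
\begin{enumerate}
\item Every state satisfying \eqref{B} has $N\cdot\p_\xi V\leq-\kappa$ at the minimum points of $\mu$. In particular $t_1\leq\mu_*(0)/\kappa$.
\item For each $k\geq k_0$ there is $m$, with $k\leq m\leq C_{d,k}\Lambda$, such that
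\begin{equation}\label{IB}\tag{IB}
\nrm{\Theta(t)-\Theta(0)}_{C^k}\leq C\mu_*(0)^{1/2}\qquad\text{for }0\leq t<t_1 .
\end{equation}
Here $C$ depends only on $k$, the system, $\Theta^0$ and a bound for $\nrm{\Theta(0)}_{C^m}$.
\end{enumerate}
\end{lemma}

A state with $\mu>0$ defines smooth initial data $\sigma\circ\Phi^{-1}$ together with an initial foliation.

\begin{proposition}\label{prop:near}
Let $\Theta^0$, $k$ and $m$ be as in Lemma~\ref{lem:boot}. For every $\epsilon>0$ there is $\delta>0$ such that each state $\Theta(0)$ with $\mu>0$ and $\nrm{\Theta(0)-\Theta^0}_{C^m}<\delta$ forms a regular shock at a time $T<\epsilon$. Moreover $\nrm{\Theta(t)-\Theta^0}_{C^k}<\epsilon$ on $[0,T]$.
\end{proposition}

\begin{proof}
Let $[0,T)$ be the maximal interval on which the solution and the foliation exist and \eqref{B} holds. Since $\mu_*(0)\leq C\delta$, Lemma~\ref{lem:boot} gives $T\leq C\delta$ and $\nrm{\Theta(t)-\Theta^0}_{C^k}\leq C\delta^{1/2}$. We choose $\delta$ so that both bounds are less than $\min\{\epsilon,\delta_0\}/2$.

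The data are smooth, and $\delta_0$ does not depend on $k$. So \eqref{IB} also shows that $\Theta$ is bounded in every $C^n$. By Lemma~\ref{lem:pressure}, so is $\Pi$. We treat time derivatives by induction on $j$. If $\p_t^i\Theta$ and $\p_t^i\Pi$ are bounded in every $C^n$ for $i<j$, then so is $\p_t^j\Theta$, by \eqref{evol}. Differentiating \eqref{E} $j$ times in $t$ shows that $W=\p_t^j\Pi$ solves the linear problem of Lemma~\ref{lem:linear} below, with sources that are already bounded. Hence $W$ is bounded as well. Thus $\Theta$ and $\Pi$ extend smoothly to $t=T$.

If $\mu_*(T)>0$, then $s$ and $h$ continue past $T$ by Lemma~\ref{lem:lwp}, and \eqref{B} persists. This contradicts maximality. So $\mu_*(T)=0$, and $\Theta(T)$ is compressive by the first part of Lemma~\ref{lem:boot}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $k\geq k_0$. Apply Proposition~\ref{prop:near} to $\Theta^0=\bar\Theta(\bar T)$ with $\epsilon/2$ in place of $\epsilon$, and call the resulting numbers $m_1$ and $\delta_1$. Choose $t_1\in(t_0,\bar T)$ with $\bar T-t_1<\epsilon/2$ and
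\[
\nrm{\bar\Theta(t)-\Theta^0}_{C^{m_1}}<\tfrac12\min\{\delta_1,\epsilon\}\qquad\text{for }t_1\leq t\leq\bar T .
\]
Set $m=m_1+d+1$, and let $s_0\to\bar s(0)$ in $C^m$. By Lemma~\ref{lem:lwp}, $(s,\nabla p)$ converges in $C^{m_1+1}$ uniformly on $[0,t_1]$, and so does the flow of $V$. Hence the foliation with $h(t_0)=\bar h(t_0)$ exists on $[t_0,t_1]$, and $\Theta\to\bar\Theta$ in $C^{m_1}$ there. For small $\delta$, Proposition~\ref{prop:near} applies from time $t_1$ and gives the first assertions.

The cubic and point shock conditions are open in $C^3$ among states whose $\mu$ has a zero, so they persist. For \eqref{cube} we may assume $t\geq t_0$. The chain rule gives $|\nabla^2s|\leq C\mu_*^{-3}$. By \eqref{Gamma} and compactness, $|\p_\xi\bar\sigma|\geq c$ wherever $\bar\mu\leq c$. The same holds for $\Theta$, with $c/2$ in place of $c$, if $\epsilon$ is small. Evaluating $\p_1s$ at a minimum of $\mu$ gives $\mu_*^{-1}\leq C(1+\nrm{\nabla s}_{L^\infty})$.
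\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Translate so that $x_0=0$. For $0\leq\delta<1$ let
\[
h^\delta=\xi-\frac{1-\delta}{2\pi}\,\sin(2\pi\xi)\prod_j\cos^2(\pi y_j),\qquad \sigma^\delta=s_0\circ\Phi^\delta+\eta\psi .
\]
Here $\psi$ is smooth, supported close to $q=0$, and has $\p_\xi\psi(0)=1$. For $\delta>0$ we have $\mu>0$. For $\delta=0$, the function $\mu$ has a single nondegenerate zero at $q=0$. At that point $N=e_1$ and $\p_\xi\sigma^0=\eta$.

When $\delta=\eta=0$, the solution of \eqref{E} is $(\nabla p_0)\circ\Phi^0$. By Lemma~\ref{lem:pressure}, $\Gamma$ keeps its sign at $q=0$ when $\delta=0$ and $|\eta|$ is small. Fix a small $\eta$ of the opposite sign. By \eqref{Gamma}, the state with $\delta=0$ is compressive. For small $\delta>0$, Proposition~\ref{prop:near} applies to the data $\tilde s_0=s_0+\eta\,\psi\circ(\Phi^\delta)^{-1}$. Closeness in $C^3$ shows that the shock is a point shock near $0$.
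\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar} and of Theorem~\ref{thm:finger}(1)]
By \eqref{planar}, the planar solution forms a regular shock. It is cubic when the global minima of $v$ are nondegenerate. So Theorem~\ref{thm:planar} follows from Theorem~\ref{thm:main} with $k=3$ and Lemma~\ref{lem:descr}.

For the planar state, $N=e_1$, $U_\perp=0$ and $\nabla_y\Theta=0$. Hence
\[
c_1=\frac{2Q\max|(\lambda'/\lambda)(\bar s_0)\,\bar s_0'|}{\min\lambda(\bar s_0)},\qquad c_2=\max|(f'\lambda)(\bar s_0)|,\qquad \kappa=\frac Q2\max\big(-f''(\bar s_0)\bar s_0'\big).
\]
For $\bar s_0=s^\circ+\varepsilon\sin2\pi x_1$, it follows that $\Lambda\to2+4\gamma$ as $\varepsilon\to0$. This gives $m\leq C_d(1+\gamma)$.
\end{proof}

\section{Lemmas on the pressure equation}\label{sec:pressure}

Throughout this section $\Theta$ is a state. The first lemma recovers an unweighted norm from norms weighted by $\mu$.

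\begin{lemma}[Trace inequality]\label{lem:trace}
Let $W$ be a smooth vector-valued function with $|\p_\xi W|\leq L(|W|+\mu|\nabla_yW|)+g$. Then
\[
\nrm W^2\leq C_L\big(\nrm{\sqrt\mu\,W}^2+\nrm{\sqrt\mu\,W}\,\nrm{\sqrt\mu\,\nabla_yW}+\nrm g^2\big).
\]
\end{lemma}

\begin{proof}
Fix $y$. Gr\"onwall's inequality in $\xi$ gives, for all $\xi$ and $\xi'$,
\[
|W(\xi,y)|^2\leq e^{2L+1}\Big(|W(\xi',y)|^2+\int_0^1\big(2L\mu|W||\nabla_yW|+g^2\big)(\xi'',y)\,d\xi''\Big).
\]
Average over $\xi'$ with the probability measure $\mu(\xi',y)\,d\xi'$. Then integrate in $\xi$ and $y$.
\end{proof}

\begin{lemma}[Linear estimate]\label{lem:linear}
Let $W,a,b$ be smooth periodic vector fields. Suppose that $\omega(W)+a$ is the gradient of a periodic function and that $\dv_q(\varphi(AW)+b)=0$. Then, for every $k$,
\[
\nrm W_{C^k}\leq C\big(\nrm a_{C^{k+d+2}}+\nrm b_{C^{k+d+2}}\big),
\]
where $C$ depends only on $k$, the system and a bound for $\nrm\Theta_{C^{k+d+3}}$.
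\end{lemma}

\begin{proof}
\emph{Step 1: a first-order system.} Write $\hat\omega=\omega(W)+a$ and $\hat\varphi=\varphi(AW)+b$, and regroup their components as
\[
Y=(\hat\varphi_1,\hat\omega_\perp),\qquad F=(\hat\omega_1,\hat\varphi_\perp).
\]
The hypotheses give
\begin{equation}\label{YF}
\p_\xi Y=(-\dv_yF_\perp,\ \nabla_yF_1),\qquad \int Z^\alpha Y\cdot Z^\alpha F\,dq=\int Z^\alpha\hat\omega\cdot Z^\alpha\hat\varphi\,dq=0 .
\end{equation}
Let $\mathcal L$ be as in \eqref{LPsi}, and let $\mathcal KW=(W_1,(AW)_\perp)$. Then
\[
Y=\mathcal LW+(b_1,a_\perp),\qquad F=\mu\mathcal KW+(a_1,b_\perp).
\]
Since $\mathcal LW\cdot\mathcal KW=W\cdot AW$, the matrix $\mathcal L$ is invertible, and $\mathcal B=\mathcal K\mathcal L^{-1}$ satisfies $Y\cdot\mathcal BY\geq c|Y|^2$. We obtain
\[
F=\mu\mathcal BY+H,\qquad H=(a_1,b_\perp)-\mu\mathcal B\,(b_1,a_\perp).
\]
Put $I_n=\sum_{|\alpha|\leq n}\nrm{\sqrt\mu\,Z^\alpha Y}$ and $J_n=\nrm Y_n$.

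\emph{Step 2: weighted bounds.} The orthogonality in \eqref{YF} with $\alpha=0$ gives $I_0^2\leq C\nrm HJ_0$. For $1\leq|\alpha|\leq n$ we expand $Z^\alpha F$ by the Leibniz rule. The term $\mu\mathcal BZ^\alpha Y$ is coercive. By \eqref{glaeser} we have $|\nabla_y(\mu\mathcal B)|\leq C\sqrt\mu$. So the terms with one derivative on $\mu\mathcal B$ contribute at most $CI_nJ_{n-1}$. In all other terms we move one derivative off $Z^\alpha Y$, and they contribute at most $CJ_{n-1}(J_{n-1}+\nrm H_{n+1})$. Therefore
\begin{equation}\label{In}
I_n\leq C\big(J_{n-1}+\nrm H_{n+1}\big)\qquad(n\geq1).
\end{equation}

\emph{Step 3: unweighted bounds.} By \eqref{YF}, Lemma~\ref{lem:trace} applies to the array $(Z^\alpha Y)_{|\alpha|\leq n}$, with $\nrm g\leq C\nrm H_{n+1}$. Using \eqref{In} for $I_{n+1}$, we get
\[
J_n^2\leq C\big(I_nI_{n+1}+\nrm H_{n+1}^2\big)\leq C\big(I_n(J_n+\nrm H_{n+2})+\nrm H_{n+1}^2\big).
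\]
Hence $J_n\leq C(I_n+\nrm H_{n+2})$ for all $n\geq0$. For $n=0$, the bound on $I_0$ gives $J_0\leq C\nrm H_2$. Induction with \eqref{In} then gives $J_n\leq C\nrm H_{n+2}$. The constant involves $n+2$ derivatives of $\mu\mathcal B$.

Finally, the first equation in \eqref{YF} trades $\xi$ derivatives for $y$ derivatives. So $\nrm Y_{H^n}\leq C\nrm H_{H^{n+2}}$. Take $n=k+d$ and use Sobolev embedding.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pressure}]
Uniqueness follows from Lemma~\ref{lem:linear} with $a=b=0$. The bound on $\Pi$ follows by taking $a=0$ and $b=\varphi(G)$. For two states, use tildes for the objects attached to $\tilde\Theta$. Then $W=\Pi-\tilde\Pi$ satisfies the hypotheses of Lemma~\ref{lem:linear} with
\[
a=\omega(\tilde\Pi)-\tilde\omega(\tilde\Pi),\qquad b=\varphi(A\tilde\Pi+G)-\tilde\varphi(\tilde U).
\]
This gives the Lipschitz bound, with $r=2d+8$.

If $\mu>0$, a solution exists by the usual elliptic theory in the variable $x$. In general, replace $h$ by $(1-\epsilon)h+\epsilon\xi$. By the Lipschitz bound, the corresponding solutions converge in every $C^k$ as $\epsilon\to0$, and the limit solves \eqref{E}.
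\end{proof}

\section{Estimates on $\Theta$: proof of Lemma~\ref{lem:boot}}\label{sec:est}

\subsection{Consequences of the bootstrap assumption}

By Lemma~\ref{lem:pressure}, assumption \eqref{B} implies
\[
\nrm{\Theta-\Theta^0}_{C^3}+\nrm{\Pi-\Pi[\Theta^0]}_{C^3}\leq C\delta_0 .
\]
At a minimum point of $\mu$ we have $\mu^0\leq C\delta_0$, so such a point is close to $\{\mu^0=0\}$. For small $\delta_0$ it follows that $N\cdot\p_\xi V\leq-\kappa$ there. Since $\nabla_y\mu=0$ at a minimum, the locally Lipschitz function $\mu_*(t)$ satisfies $\frac{d}{dt}\mu_*\leq-\kappa$ almost everywhere. This proves the first part of Lemma~\ref{lem:boot}. It also gives
\begin{equation}\label{int}
\int_0^t\frac{dt'}{\mu_*(t')}\leq\frac1\kappa\log\frac1{\mu_*(t)},\qquad \int_0^t\frac{dt'}{\mu_*(t')^{1/2}}\leq\frac2\kappa\,\mu_*(0)^{1/2}.
\end{equation}

Let $c_1,c_2$ be the numbers \eqref{c12} for $\Theta^0$. Fix $\tilde c_1>c_1$ and $\tilde c_2>c_2$ with $\tilde c_1\tilde c_2\leq c_1c_2+\kappa$. We decrease $\delta_0$ so that, for every state satisfying \eqref{B}, the quantities \eqref{c12} are at most $\tilde c_1$ and $\tilde c_2$. This fixes $\delta_0$.

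Let $m\geq4$, and set
\[
E=1+\nrm\Theta_m+\nrm\Xi_{m-1},\qquad I=\nrm{\sqrt\mu\,Z^m\Pi},\qquad J=\nrm\Pi_{m-1}.
\]
Constants $C_m$ depend only on $m$, the system and $\Theta^0$. We use the $C^3$ bounds on $\Theta$ and $\Pi$ without further mention.

\subsection{Top-order estimates on the pressure}

\begin{lemma}\label{lem:J}
For every $\eta>0$ we have $J\leq\eta I+C_{m,\eta}E$.
\end{lemma}

\begin{proof}
Let $W=Z^{m-1}\Pi$ and $K=\nrm\Pi_{m-2}$. Apply $Z^\beta$, with $|\beta|=m-1$, to \eqref{normal}, and consider first the product $(\mu\mathcal C)\nabla_y\Pi$. The terms with at most one derivative on $\mu\mathcal C$ are bounded pointwise by $C_m(|W|+\mu|\nabla_yW|)$. The others are products of derivatives of $Z^2(\mu\mathcal C)$ and of $\nabla_y\Pi$, of total order $m-3$. By \eqref{moser}, their $L^2$ norm is at most $C_m(E+K)$. Next, by \eqref{moser2}, $Z^\beta(\mathcal E\Xi)$ is $O(|W|)$ plus a term of $L^2$ norm at most $C_m(E+K)$.

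Lemma~\ref{lem:trace} now gives
\[
\nrm W^2\leq C_m\big(\nrm{\sqrt\mu\,W}^2+\nrm{\sqrt\mu\,W}\,I+(E+K)^2\big).
\]
One integration by parts in $y$ shows that $\nrm{\sqrt\mu\,W}^2\leq C_mK(I+J)$. By Young's inequality, for every $\eta'>0$,
\[
J\leq\nrm W+K\leq\eta'(I+J)+C_{m,\eta'}(E+K).
\]
Since $\nrm\Pi\leq C$, interpolation gives $K\leq\eta''J+C_{m,\eta''}$. Choose $\eta'$ small, and then $\eta''$ small.
\end{proof}

The next lemma is the key estimate. The coefficient $\tilde c_1$ in it does not depend on $m$.

\begin{lemma}\label{lem:I}
We have
\begin{equation}\label{Iest}
I\leq\mu_*^{-1/2}\big(\tilde c_1\nrm{Z^m\Theta}+C_m\nrm\Xi_{m-1}\big)+C_mE .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the good unknown.} Fix $|\alpha|=m$, and write $\dot w=Z^\alpha w$. The fields $Z^\alpha\omega(\Pi)$ and $Z^\alpha\varphi(U)$ contain $m+1$ derivatives of $h$. To remove them, set
\begin{align*}
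\hat\omega&=Z^\alpha\omega(\Pi)-\nabla_q(\Pi_1\dot h),\\
\hat\varphi&=Z^\alpha\varphi(U)+\big(\dv_y(U_\perp\dot h),\ -\p_\xi(U_\perp\dot h)\big).
\end{align*}
The first field is still a gradient and the second is still divergence free, so $\int\hat\omega\cdot\hat\varphi\,dq=0$. The Leibniz rule gives $\hat\omega=\omega(\dot\Pi)+a$ and $\hat\varphi=\varphi(\dot U)+b$, where
\begin{align*}
a_1&=-\dot h\,\p_\xi\Pi_1+[Z^\alpha,\mu,\Pi_1],& a_\perp&=-\dot h\,\nabla_y\Pi_1+[Z^\alpha,\Pi_1,\nabla_yh],\\
b_1&=\dot h\dv_yU_\perp-\textstyle\sum_j[Z^\alpha,\p_{y_j}h,(U_\perp)_j],& b_\perp&=-\dot h\,\p_\xi U_\perp+[Z^\alpha,\mu,U_\perp].
\end{align*}
Write $\dot U=A\dot\Pi+e$. By \eqref{moser2},
\[
\nrm a+\nrm b+\nrm e\leq C_m(E+J).
\]
Expanding the orthogonality relation and using \eqref{pair}, we find
\[
\int\mu\,\dot\Pi\cdot A\dot\Pi=-\int\Big(\mu\,\dot\Pi\cdot e+\omega(\dot\Pi)\cdot b+a\cdot\varphi(A\dot\Pi)+a\cdot\varphi(e)+a\cdot b\Big).
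\]
The terms that do not contain $\dot\Pi$ are at most $C_m(E+J)^2$. The terms that contain $\mu\dot\Pi$ are at most $C_mI(E+J)$. In the notation \eqref{LPsi}, what remains is
\begin{equation}\label{sing}
-\int\mathcal L\dot\Pi\cdot(a_1,b_\perp)=\int\dot h\;\dot\Pi\cdot\mathcal L^T\p_\xi\Psi-\int\mathcal L\dot\Pi\cdot[Z^\alpha,\mu,\Psi].
\end{equation}

\emph{Step 2: the terms without a factor $\mu$.} The first integral on the right of \eqref{sing} is at most
\[
\tfrac12a_0\tilde c_1\,\mu_*^{-1/2}\nrm{\sqrt\mu\,\dot\Pi}\,\nrm{\dot h}.
\]
The commutator is a linear combination of the terms $Z^\beta\mu\,Z^{\alpha-\beta}\Psi$ with $1\leq|\beta|\leq m-1$. Note that $\nrm\Psi_{m-1}\leq C_m(E+J)$. There are three cases.
\begin{itemize}
\item If $|\beta|=1$, then $|Z^\beta\mu|\leq C\sqrt\mu$ by \eqref{glaeser}. The contribution is at most $C_mI(E+J)$.
\item If $|\beta|=m-1$, the contribution is at most $C_m\mu_*^{-1/2}I\,\nrm\Xi_{m-1}$.
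\item If $2\leq|\beta|\leq m-2$, we move one derivative off $\dot\Pi$. This leaves products of derivatives of $Z^2\mu$ and $Z^2\Psi$, of total order at most $m-3$. By \eqref{moser}, the contribution is at most $C_mJ(E+J)$.
\end{itemize}

\emph{Step 3: conclusion.} Sum over $\alpha$, and apply the Cauchy--Schwarz inequality to the sum of the main terms. This gives
\[
a_0I^2\leq\mu_*^{-1/2}I\Big(\tfrac12a_0\tilde c_1\nrm{Z^m\Theta}+C_m\nrm\Xi_{m-1}\Big)+C_m(I+E+J)(E+J).
\]
By Lemma~\ref{lem:J} with $\eta$ small, the last term is at most $\frac12a_0I^2+C_mE^2$. Solving the quadratic inequality for $I$ gives \eqref{Iest}.
\end{proof}

\subsection{Top-order energy estimate}

\begin{lemma}\label{lem:top}
For every $m\geq4$ we have $E(t)+J(t)\leq C_mE(0)\,\mu_*(t)^{-\Lambda}$.
\end{lemma}

\begin{proof}
Apply $Z^\alpha$, with $|\alpha|=m$, to \eqref{evol}. By \eqref{moser2},
\[
DZ^\alpha\Theta=(\p_\Pi\mathcal F)Z^\alpha\Pi-\big((\p_\Pi V_\perp)Z^\alpha\Pi\big)\cdot\nabla_y\Theta+\mathcal R_\alpha,\qquad \nrm{\mathcal R_\alpha}\leq C_m(E+J).
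\]
Since $\dv_yV_\perp$ is bounded and $\nrm{Z^m\Pi}\leq\mu_*^{-1/2}I$, we obtain
\begin{equation}\label{dTheta}
\frac d{dt}\nrm{Z^m\Theta}\leq\tilde c_2\,\mu_*^{-1/2}I+C_m(E+J).
\end{equation}
Next apply $Z^\beta$, with $|\beta|\leq m-1$, to \eqref{evolXi}. The only term with $m$ derivatives of $\Pi$ carries the factor $\mu$. So \eqref{moser} gives
\begin{equation}\label{dXi}
\frac d{dt}\nrm\Xi_{m-1}\leq C_m(I+E+J).
\end{equation}

Choose $L=L(m)\geq1$ so that $\tilde c_1L$ exceeds the coefficient of $\nrm\Xi_{m-1}$ in \eqref{Iest}. Define
\[
\mathsf E=1+\nrm{Z^m\Theta}+L\nrm\Xi_{m-1},
\]
which is comparable to $E$ with constants depending on $m$. Lemmas~\ref{lem:J} and~\ref{lem:I} give
\[
I\leq\big(\tilde c_1\mu_*^{-1/2}+C_m\big)\mathsf E,\qquad J\leq C_m\mu_*^{-1/2}\mathsf E .
\]
Adding \eqref{dTheta} and $L$ times \eqref{dXi}, we arrive at
\[
\frac{d\mathsf E}{dt}\leq\Big(\frac{\tilde c_1\tilde c_2}{\mu_*}+\frac{C_m}{\mu_*^{1/2}}\Big)\mathsf E .
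\]
By \eqref{int}, $\mathsf E(t)\leq C_m\mathsf E(0)\,\mu_*^{-\tilde c_1\tilde c_2/\kappa}$. The lemma follows because $\tilde c_1\tilde c_2/\kappa+\frac12\leq\Lambda$.
\end{proof}

\subsection{Lower-order estimates}

We now prove \eqref{IB}. Fix $k\geq k_0$. Let $\theta\in(0,\frac12]$ be a number to be chosen in terms of $d$ and $k$ only, and let $m$ be the least integer with
\[
m-1\geq(k+d+2)\Lambda/\theta .
\]
Constants may now depend on $\nrm{\Theta(0)}_{C^m}$. We call a function \emph{tempered} if its supremum at time $t$ is at most $C\mu_*(t)^{-\nu\theta}$, where $\nu$ depends only on $d$ and $k$. Products of tempered functions are tempered. So are their time integrals, since $\mu_*$ decreases and $t_1\leq1/\kappa$.

We claim that, for $0\leq j\leq k+1$,
\begin{equation}\label{Pj}
\p_\xi^iZ^\alpha(\Theta,\Pi)\ \text{ is tempered whenever }\ i\leq j\ \text{ and }\ i+|\alpha|\leq k+1 .
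\end{equation}

\emph{The case $j=0$.} Interpolate between Lemma~\ref{lem:top} and the uniform $L^2$ bounds. By the choice of $m$,
\[
\nrm{(\Theta,\Xi,\Pi)}_{k+d+2}\leq C\mu_*^{-\theta}.
\]
By \eqref{normal}, also $\nrm{\p_\xi\Pi}_{k+d+1}\leq C\mu_*^{-\theta}$. The Sobolev inequality $\nrm w_{L^\infty}\leq C(\nrm w_d+\nrm{\p_\xi w}_d)$ now gives \eqref{Pj} for $j=0$.

\emph{The inductive step.} Assume \eqref{Pj} for some $j\leq k$. Equation \eqref{evolXi} is linear in $\Xi$, so we may write it as
\[
D\Xi=\mathcal M(q,\Theta,\nabla_y\Theta,\Pi,\nabla_y\Pi)\,\Xi .
\]
We show by induction on $n$ that $w=\p_\xi^jZ^n\Xi$ is tempered for $j+n\leq k$. Apply $\p_\xi^jZ^n$ to the equation. The terms that contain $w$ have bounded coefficients, which come from $\mathcal M$ and $\nabla_yV_\perp$. In every other term, each factor is of one of three kinds:
\begin{itemize}
\item a smooth function of bounded quantities;
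\item a derivative of $\Theta$ or $\Pi$ covered by \eqref{Pj}, which includes the derivatives of $\Xi$ with fewer than $j$ derivatives in $\xi$;
\item a derivative $\p_\xi^jZ^\beta\Xi$ with $|\beta|<n$.
\end{itemize}
All of these are tempered. Gr\"onwall's inequality along the integral curves of $D$ shows that $w$ is tempered. This bounds $\p_\xi^{j+1}Z^n\Theta$. Applying $\p_\xi^jZ^n$ to \eqref{normal} then bounds $\p_\xi^{j+1}Z^n\Pi$. So \eqref{Pj} holds for $j+1$.

By \eqref{evol} and \eqref{Pj}, we have $\nrm{\p_t\Theta}_{C^k}\leq C\mu_*^{-\nu\theta}$ for some $\nu=\nu(d,k)\geq1$. Choose $\theta=1/(2\nu)$. Then $m\leq C_{d,k}\Lambda$, and \eqref{IB} follows from \eqref{int}. This completes the proof of Lemma~\ref{lem:boot}. \qed

\section{Growth of fingers: proof of Theorem~\ref{thm:finger}(2)}\label{sec:finger}

Write $\ell=\lambda'/\lambda$ and $\mathcal I=[s^\circ-2\varepsilon,s^\circ+2\varepsilon]$. We fix $\varepsilon$ so small that $f''\neq0$ and $|\gamma(\cdot)-\gamma|\leq1$ on $\mathcal I$, and
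\begin{equation}\label{sharp}
\frac{\max_{\mathcal I}|f'|\,\max_{\mathcal I}|\ell|}{\min_{\mathcal I}|f''|}\Big(\frac{\max_{\mathcal I}\lambda}{\min_{\mathcal I}\lambda}\Big)^{1/2}\leq\gamma+\frac12 .
\end{equation}
Constants may now depend on $f$, $\lambda$, $s^\circ$ and $\varepsilon$. Let $\tau=\bar T-t$. By Section~\ref{sub:planar}, $\bar\mu\geq\tau/\bar T$, and $Qf''(\bar s)\p_1\bar s=v/\bar\mu$ along characteristics. Hence
\begin{equation}\label{bg}
|Qf''(\bar s)\p_1\bar s|\leq\tau^{-1}+C,\qquad |\nabla^2\bar s|\leq C\tau^{-3}.
\end{equation}

\subsection{The growing wave}

Define $B(t,x_1)$ by $B(t,\bar h(t,\xi))=\bar\mu(t,\xi)^{-1-\gamma(\bar s_0(\xi))}$. Then $B(0,\cdot)=1$ and
\[
\p_tB+Qf'(\bar s)\p_1B+Q\,\p_1\bar s\,(f''+f'\ell)(\bar s)\,B=0 .
\]
Direct differentiation gives $|B|\leq C\tau^{-\gamma-2}$ and $|\p_1B|\leq C\tau^{-\gamma-4}$. For small $\tau$ we have $\bar\mu\leq C\tau$ on a $\xi$-interval of length $\tau$. Therefore
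\[
\nrm B^2=\int\bar\mu^{-1-2\gamma(\bar s_0)}\,d\xi\geq c\,\tau^{2-2\gamma}.
\]

Let $k$ be a large integer, and set
\[
\tau_1=k^{-1/(2d+12)},\qquad t_1=\bar T-\tau_1,\qquad \delta=\tau_1^{\,4d+18+\gamma},\qquad \rho(t)=\delta\,\tau^{-\gamma-2}.
\]
Then $\rho\leq\rho(t_1)=\tau_1^{4d+16}$ on $[0,t_1]$. We take the data
\[
s_0=\bar s_0+\delta\cos2\pi kx_2 .
\]
Since $(2d+12)m\leq\gamma$, we have $\delta k^m\leq\tau_1^{4d+18}$. So $s_0\to\bar s_0$ in $C^m$ as $k\to\infty$. The solution $s$ is constant along characteristics, so it takes values in $\mathcal I$ for large $k$.

The approximate perturbations of $\bar s$ and of $Qe_1$ are
\[
\tilde r=\delta B\cos2\pi kx_2,\qquad \tilde w=Q\ell(\bar s)\,\tilde r\,e_1-\frac{\delta Q\,\p_1(\ell(\bar s)B)}{2\pi k}\,\sin(2\pi kx_2)\,e_2 .
\]
The field $\tilde w$ is divergence free. On $[0,t_1]$ we have $|\tilde r|\leq C\rho$ and $|\tilde w_2|\leq C\rho\tau^{-2}k^{-1}\leq C\tau_1^5\rho$.

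\subsection{Control of the remainder}

Put $r=s-\bar s$, $w=u-Qe_1$, $z=r-\tilde r$ and $\zeta=w-\tilde w$. Then $z(0)=0$. Fix a large number $L$, and suppose that on some interval $[0,t_2]\subset[0,t_1]$,
\begin{equation}\label{boot2}
\nrm{\nabla^2s}_{L^\infty}\leq L\tau^{-3},\qquad \nrm z\leq\rho .
\end{equation}
Then $\nrm r\leq C\rho$. The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{rC1}
\nrm r_{C^1}\leq C\nrm r^{\frac2{d+4}}\nrm r_{C^2}^{1-\frac2{d+4}}\leq C_L\tau_1^8\tau^{-3}\leq C_L\tau_1^5 .
\end{equation}

Subtracting the two Darcy laws, we find
\[
w=Q\Big(\frac{\lambda(s)}{\lambda(\bar s)}-1\Big)e_1-\lambda(s)\nabla(p-\bar p).
\]
Consequently
\[
\zeta=\big(Q\ell(\bar s)z+O(r^2)\big)e_1-\tilde w_2e_2-\lambda(s)\nabla(p-\bar p).
\]
Both $w$ and $\zeta$ are divergence free. Testing these identities with $w/\lambda(s)$ and $\zeta/\lambda(s)$ gives $\nrm w\leq C\nrm r$ and
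\begin{equation}\label{zeta}
\nrm\zeta\leq Q\max_{\mathcal I}|\ell|\Big(\frac{\max_{\mathcal I}\lambda}{\min_{\mathcal I}\lambda}\Big)^{1/2}\nrm z+C_L\tau_1^5\rho .
\end{equation}

Next subtract the equations for $\bar s$ and $\tilde r$ from the equation for $s$. The result is
\[
\p_tz+Qf'(\bar s)\p_1z+\p_1\bar s\,\big(Qf''(\bar s)z+f'(\bar s)\zeta_1\big)=\mathcal Q,
\]
where $|\mathcal Q|\leq C(|r|+|w|)(|\nabla r|+\tau^{-1}|r|)$. By \eqref{rC1}, $\nrm{\mathcal Q}\leq C_L\tau_1^5\rho/\tau$. In the $L^2$ estimate, the two terms that are linear in $z$ contribute the rate $\frac12\tau^{-1}+C$, by \eqref{bg}. The term with $\zeta_1$ contributes the rate $(\gamma+\frac12)\tau^{-1}+C$, by \eqref{sharp}, \eqref{bg} and \eqref{zeta}. Thus
\[
\frac d{dt}\nrm z\leq\Big(\frac{\gamma+1}{\tau}+C\Big)\nrm z+C_L\tau_1^5\,\frac{\rho}{\tau}.
\]
Multiply by $\tau^{\gamma+1}e^{-Ct}$ and integrate, using $\rho=\delta\tau^{-\gamma-2}$. We obtain
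\begin{equation}\label{zfinal}
\nrm z\leq C_L\tau_1^5\rho\qquad\text{on }[0,t_2].
\end{equation}
For large $k$ this improves the second bound in \eqref{boot2}. By continuity, the first bound in \eqref{boot2} alone implies \eqref{rC1} and \eqref{zfinal}.

\subsection{Conclusion}

Since $m\geq2$, the first bound in \eqref{boot2} holds strictly at $t=0$ when $L$ and $k$ are large. By Lemma~\ref{lem:lwp}, the solution continues as long as this bound holds. Suppose that it holds on all of $[0,t_1]$. We have
\[
\int_0^1s\cos(2\pi kx_2)\,dx_2=\tfrac12\delta B+\int_0^1z\cos(2\pi kx_2)\,dx_2 .
\]
At time $t_1$, the right side has $L^2$ norm at least $(c\tau_1^3-C_L\tau_1^5)\rho(t_1)$, by \eqref{zfinal} and the lower bound for $\nrm B$. The left side is at most $k^{-2}\nrm{\nabla^2s}_{L^\infty}$. For large $k$ it follows that
\[
\nrm{\nabla^2s(t_1)}_{L^\infty}\geq c\,k^2\tau_1^{4d+19}=c\,\tau_1^{-5}>L\tau_1^{-3},
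\]
which is a contradiction.

So there is a first time $t_2\leq t_1$ at which $\nrm{\nabla^2s}_{L^\infty}=L\tau^{-3}$. At that time, \eqref{bg} and \eqref{rC1} give $\nrm{\nabla s}_{L^\infty}\leq C\tau^{-1}+1$, with $C$ independent of $L$. Therefore
\[
\nrm{\nabla^2s(t_2)}_{L^\infty}\geq cL\big(1+\nrm{\nabla s(t_2)}_{L^\infty}\big)^3,
\]
with $c>0$ independent of $L$ and $k$. Since $L$ is arbitrary and $k$ can be taken arbitrarily large, the proof is complete. \qed

\end{document}
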